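# Near-Optimal Price Adjustment for Fisher Markets with Faster Exact Recovery of Competitive Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Jiang, and So recently gave a price-adjustment process that finds $\epsilon$-approximate competitive equilibrium (CE) prices in linear and quasi-linear Fisher markets with $m$ goods. For unit total budget, their bound is $\tilde O(1/\sqrt{\underline p\,\epsilon})$ iterations, where $\underline p\le 1/m$ is a lower bound on the prices. We give a process with the same demand feedback and the same $O(m)$ memory that needs only $\tilde O(\min\{m,1/\sqrt\epsilon\})$ iterations, whatever the valuations and the number $n$ of buyers. The dependence on $1/\epsilon$ thus becomes polylogarithmic. For all $m$ and $\epsilon$, this bound is optimal up to logarithmic factors among anonymous processes, a class that contains both their method and ours. It also yields exact CE prices after polynomially many iterations. Finally, we give a strongly polynomial algorithm that computes an exact CE in $O((m+n)^3\log(m+n))$ arithmetic operations, improving Orlin's bound by a factor of $m+n$.

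## 1 Introduction

A Fisher market sells $m$ divisible goods to $n$ buyers with fixed budgets. Prices form a *competitive equilibrium* (CE) if the buyers can choose optimal bundles that clear the market. A *price-adjustment process* searches for such prices by posting a price vector, observing aggregate demand, and revising the prices. It never sees the valuations, and the buyers compute their responses in parallel. Throughout, we measure money in units of the total budget.

Linear and quasi-linear utilities are difficult for these processes because demand is discontinuous. Tâtonnement reaches an $\epsilon$-CE in $\tilde O(1/\epsilon)$ iterations, with market-dependent constants [16]. Chen, Jiang, and So [6] smoothed the demand and added momentum. Their *accelerated price-adjustment method* (APM) stores $O(m)$ numbers and needs $\tilde O(1/\sqrt\epsilon)$ iterations [6, Theorem 4.1]. The proof shows that the hidden factor is $\underline p^{-1/2}\ge\sqrt m$, where $\underline p$ is a lower bound on the CE prices. They also recover exact CE prices after $\tilde O(1/\Delta^*)$ iterations. Here $\Delta^*$ is the smallest logarithmic gap between a buyer's best and second-best bang-per-buck at CE. This gap can be exponentially small, and they raise polynomial complexity as a direction for future work.

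Polylogarithmic dependence on $1/\epsilon$ is available at a cost. Cutting-plane methods [13] need $\tilde O(m)$ iterations but store an $m\times m$ matrix. The ascending-price algorithm of Bei, Garg, and Hoefer [5] stores only prices and demands, but it is guaranteed to halve its potential only once in order $m^3$ price updates. This leaves two questions.

**(Q1)** *How many iterations does price adjustment with $O(m)$ memory need?*

**(Q2)** *How quickly can an exact CE be found when $\Delta^*$ is tiny?*

### 1.1 Technical Contributions

For (Q1), we develop a *multiscale* APM (MAPM) that finds $\epsilon$-CE prices in

$$O\Big(\min\big\{\epsilon^{-1/2}\log^{5/2}(m/\epsilon),\ m\log^4(m/\epsilon)\big\}\Big)$$

iterations (Theorem 4.1). The first term removes the factor $\underline p^{-1/2}$ from the bound for APM. The second matches cutting-plane methods up to logarithms while using linear memory. We also prove that every anonymous process (Definition 2.2) needs $\Omega(\min\{m,\epsilon^{-1/2}\})$ iterations, even with unlimited memory (Theorem 4.2).

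The upper bound rests on three observations.

- Halving the smoothing parameter $\delta$ moves each smoothed equilibrium log-price by only $\tilde O(\min\{m\delta,\sqrt\delta\})$.
- The Hessian is a graph Laplacian, and $O(m)$ demand queries suffice to learn a good tree preconditioner for it.
- If the preconditioner stops being valid at a later iterate, the observed demand reveals this and supplies a step that decreases the objective substantially.

For (Q2), combining MAPM with the recovery oracle of [6] replaces $1/\Delta^*$ by $\log^4(1/\Delta^*)$, which is polynomial in the input size (Corollary 5.1). Given access to the valuations, we remove the dependence on $\Delta^*$ altogether. With $N=m+n+1$, we compute an exact CE in $O(N^3\log N)$ operations (Theorem 5.1). The best earlier strongly polynomial bounds that we know are $O(N^4\log N)$ for linear markets [19] (see also [22]) and $O(N^3(E+N\log N))$ for quasi-linear markets with $E$ nonzero valuations [10].

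Three limitations should be noted. The lower bound does not cover arbitrary query algorithms. MAPM, like APM, is analyzed in exact real arithmetic. The algorithm of Theorem 5.1 is centralized.

### 1.2 Further Related Work

Second-order tâtonnement [23] converges linearly, but it uses individual responses and solves a Newton system in each iteration. With full access to the data, convex flow solvers [7] give fast high-accuracy algorithms; see also [24]. We do not claim to improve their sequential running time for approximate CE. For general nonsmooth convex functions, subquadratic memory forces a superlinear number of queries [14].

Our smoothing is that of [6], and our warm start is a multiplicative tâtonnement in the spirit of [9]. The accelerated loop is a form of linear coupling [3], and our treatment of large gradient coordinates follows [2, 4]. Stability of the Hessian in $\ell_\infty$-balls underlies the matrix scaling algorithms of [2, 8]. For the closely related semi-dual of unbalanced optimal transport, Genans [11] proves a dimension-free accelerated rate locally, while his global rate depends on the smallest mass.

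Tree preconditioning goes back to Vaidya; see [20]. We build our tree from the maximum-adjacency ordering of Nagamochi and Ibaraki [15], and use the cut argument of Stoer and Wagner [21]. The lower bound adapts Nesterov's chain construction [17]. The exact algorithm combines proximity scaling [12] with Orlin's contraction of abundant arcs and his amortization for transshipment [18]. Abundant arcs were brought to Fisher markets in [19].

**Organization.** Sec. 2 fixes the model, and Sec. 3 studies the smoothed problem. Sec. 4 presents MAPM and the lower bound. Sec. 5 treats exact CE, and Sec. 6 concludes. The proofs are in the appendices.

**Notation.** Let $[m]=\{1,\dots,m\}$ and $V=\{0\}\cup[m]$. A vector $h\in\mathbb R^m$ is extended to $V$ by $h_0=0$, and $\operatorname{osc}(h)=\max_Vh_j-\min_Vh_j$. We write $h(S)=\sum_{j\in S}h_j$, $\|h\|_P^2=h^\top Ph$, and $\mathbf 1_S$ for the indicator vector of $S$. The notation $\tilde O$ hides logarithmic factors.

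## 2 Preliminary: CE and Price Adjustment

Each good has unit supply. Buyer $i$ has a budget $B_i>0$ and valuations $v_{ij}\ge0$, and the matrix $v$ has no zero row or column. The utility of a bundle $x_i$ is $\sum_jv_{ij}x_{ij}$ in the linear case and $\sum_j(v_{ij}-p_j)x_{ij}$ in the quasi-linear case. At a CE, each buyer receives a best affordable bundle and every good is sold out.

Put $a_{ij}=\log v_{ij}$. Index $0$ stands for keeping money, with $a_{i0}=0$ in the quasi-linear case and $a_{i0}=-\infty$ in the linear case. The CE prices $p^*$ are unique and positive, and $\mu^*=\log p^*$ minimizes the following function [6, Sec. 3]:

$$F(\mu)=\sum_{j\in[m]}e^{\mu_j}+\sum_iB_i\max_{j\in V}\{a_{ij}-\mu_j\}.$$

Dividing all budgets, valuations, and prices by $\|B\|_1$ divides $F$ by $\|B\|_1$. We therefore assume $\|B\|_1=1$. In other units, $\epsilon$ should be replaced by $\epsilon/\|B\|_1$.

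**Definition 2.1** ([6]). The vector $e^\mu$ is an *$\epsilon$-CE price vector* if $F(\mu)-F(\mu^*)\le\epsilon$.

The second sum in $F$ has subgradient $-p^*$ at $\mu^*$. Hence, with $u=\mu-\mu^*$,

$$F(\mu)-F(\mu^*)\ge\sum_jp_j^*(e^{u_j}-1-u_j)\ge\frac13\sum_jp_j^*\min\{u_j^2,1\}.\tag{2.1}$$

For $\delta>0$, let $F_\delta$ be obtained by replacing each maximum in $F$ with $\delta\log\sum_{j\in V}e^{(a_{ij}-\mu_j)/\delta}$. Then $F\le F_\delta\le F+\delta\log(m+1)$, and $\nabla_jF_\delta(\mu)=e^{\mu_j}-D^\delta_j(\mu)$, where

$$D_j^\delta(\mu)=\sum_iB_i\lambda_{ij},\qquad\lambda_{ij}=\frac{e^{(a_{ij}-\mu_j)/\delta}}{\sum_{k\in V}e^{(a_{ik}-\mu_k)/\delta}}.$$

We call $D^\delta(\mu)$ the *demand*. It costs $O(mn)$ operations to evaluate and is exactly the feedback used by APM.

**Definition 2.2.** In each *iteration*, a price-adjustment process posts $(\mu,\delta)$ and observes $D^\delta(\mu)$. A deterministic process is *anonymous* if it names at most one good per iteration and obeys the following rule: two goods that have never been named, and have had equal demands in every earlier iteration, receive equal prices. Its final output is unrestricted.

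APM started from uniform prices is anonymous and names no good. Naming allows a process to break ties and to probe individual goods.

## 3 Structure of the Smoothed Problem

Fix $\epsilon\in(0,1/2]$ and put

$$\eta=\Big(\frac{\epsilon}{10^4m}\Big)^2,\qquad\Lambda=\log\frac1\eta>19,\qquad\delta_0=(50\Lambda)^{-2},\qquad\delta_\epsilon=\frac\epsilon{8+2\log(m+1)}.$$

Both $\delta_0$ and $\delta_\epsilon/2$ are at least $\eta$. To eliminate $\underline p$, the process adds $\eta$ to the demand for each good. That is, it works with

$$\hat F_\delta(\mu)=F_\delta(\mu)-\eta\sum_j\mu_j.$$

This function is coercive and strictly convex. Let $\mu^\delta$ be its minimizer. The prices $p=\exp(\mu^\delta)$ satisfy $p_j=D^\delta_j(\mu^\delta)+\eta$, so

$$p_j\ge\eta\quad(j\in[m]),\qquad\sum_jp_j\le2.\tag{3.1}$$

**Lemma 3.1.** Let $\eta\le\delta\le\delta_0$.

1. The map $\mu_j\mapsto\big(\mu_j+\delta\log(D_j^\delta(\mu)+\eta)\big)/(1+\delta)$ is an $\ell_\infty$-contraction with factor $1/(1+\delta)$ and fixed point $\mu^\delta$.
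2. $\|\mu^{2\delta}-\mu^\delta\|_\infty\le\min\{10\Lambda m\delta,\ 8\Lambda\sqrt\delta\}$.
3. If $\delta\le\delta_\epsilon$ and $\|\mu-\mu^\delta\|_\infty\le\delta$, then $e^\mu$ is an $\epsilon$-CE price vector.

We next describe the curvature of these functions. A function $G$ on $\mathbb R^m$ is of *logit type* if its Hessian is a nonnegative combination (a sum or an integral) of Hessians of functions $x\mapsto\log\sum_{j\in V}e^{c_j-x_j}$, with $c_j\in[-\infty,\infty)$.

For $0<\delta<1$, the function $e^{\delta x_j}$ is of logit type. Indeed, $\int_{\mathbb R}e^{\delta c}e^{c-x_j}(1+e^{c-x_j})^{-2}\,dc$ is a finite positive multiple of $e^{\delta x_j}$. Hence $x\mapsto\hat F_\delta(\bar\mu+\delta x)$ is of logit type for every $\bar\mu$.

A function of logit type has weights $W_{jk}(x)\ge0$ such that

$$u^\top\nabla^2G(x)u=\sum_{\{j,k\}\subseteq V}W_{jk}(x)(u_j-u_k)^2.$$

Let $W(x;S)$ be the total weight of the pairs separated by $S\subseteq V$. In sums over subsets of $V$, we use the convention $\nabla_0G=-\sum_{j\in[m]}\nabla_jG$. Given $x$ and $h$, define

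$$\varphi(t)=\sum_{j\in V:\,h_j>t}\big(\nabla_jG(x+h)-\nabla_jG(x)\big),\qquad J(t)=\int_{t-2}^{t+2}\varphi(r)\,dr.$$

Thus $\varphi(t)$ is the net amount of money driven across level $t$ by the price change $h$. Let $\chi_t$ be the projection of $\mathbb R$ onto $[t-2,t+2]$, and put $\psi^t_j=\chi_t(h_j)-\chi_t(0)$. Then

$$J(t)=\langle\nabla G(x+h)-\nabla G(x),\psi^t\rangle.$$

**Lemma 3.2.** Let $G$ be of logit type.

1. If $\operatorname{osc}(h)\le1/4$, then $\frac12W_{jk}(x)\le W_{jk}(x+h)\le2W_{jk}(x)$ for all $j,k$.
2. $0\le\varphi(t)\le\|\nabla G(x+h)-\nabla G(x)\|_1$. If $G(x)=G_1(x)+g(x_j)$ with both summands of logit type, then $|g'(x_j+h_j)-g'(x_j)|\le\max_t\varphi(t)$.
3. If $t<t+\gamma$ are consecutive values in $\{h_j:j\in V\}$, then $\varphi(t)\ge(1-e^{-\gamma})\,W(x;\{j:h_j>t\})$.
4. $\nabla^2G(x+h)\preceq e\nabla^2G(x)+7\operatorname{diag}(J(h_1),\dots,J(h_m))$.
5. $(\psi^t)^\top\nabla^2G(x+h)\psi^t\le5J(t)$.

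Parts 4 and 5 hold for displacements $h$ of any size. Part 4 says that large new curvature is visible in the demand. Part 5 says that it can then be used to make progress.

## 4 Multiscale Price Adjustment

> **Multiscale APM (MAPM)**
>
> **Warm start:** Set $\delta=\delta_0$. Starting from $\mu=0$, apply the map of Lemma 3.1(1) $O(\Lambda^2\log\Lambda)$ times.
>
> **Phase:** While $\delta>\delta_\epsilon$, halve $\delta$ and set $\bar\mu=\mu$. Compute $\mu$ with $\|\mu-\mu^\delta\|_\infty\le\delta$, using a *diagonal phase* if $\delta\ge(m\Lambda^2)^{-2}$ and a *tree phase* otherwise.
>
> **Output:** $e^\mu$.

**Theorem 4.1.** For every linear or quasi-linear Fisher market and every $\epsilon\in(0,1/2]$, MAPM finds an $\epsilon$-CE price vector in

$$O\Big(\min\big\{\epsilon^{-1/2}\log^{5/2}(m/\epsilon),\ m\log^4(m/\epsilon)\big\}\Big)$$

iterations, where the implied constant is absolute. MAPM is deterministic and anonymous. It stores $O(m)$ numbers and performs $O(m\log m+m)$ operations per iteration besides the demand query.

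**Theorem 4.2.** Let $k=\lfloor\min\{m/2,\,1/(20\sqrt\epsilon)\}\rfloor\ge3$. An anonymous process that finds $\epsilon$-CE prices in all linear markets with $m$ goods needs more than $(k-1)/3$ iterations in the worst case. The same holds for quasi-linear markets.

To describe a phase, put

$$\Phi(x)=\delta^{-1}\hat F_\delta(\bar\mu+\delta x),\qquad x^*=(\mu^\delta-\bar\mu)/\delta,\qquad\bar p=e^{\bar\mu}.$$

One iteration evaluates $\nabla\Phi(x)=p-D^\delta-\eta\mathbf 1$ at the prices $p=e^{\bar\mu+\delta x}$. The task is to find $x$ with $\|x-x^*\|_\infty\le1$.

Let $R=11\Lambda/\sqrt\delta$ in a diagonal phase and $R=11\Lambda m$ in a tree phase. Since $\|\bar\mu-\mu^{2\delta}\|_\infty\le2\delta$, Lemma 3.1(2) and (3.1) give

$$\|x^*\|_\infty\le R,\qquad\delta R\le\tfrac14,\qquad\bar p_j\ge\tfrac\eta2,\qquad\|\bar p\|_1\le3,\qquad\|\nabla\Phi(0)\|_1\le5.\tag{4.1}$$

### 4.1 The Accelerated Loop

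Both kinds of phase use the same loop. Let $\Psi$ be a differentiable convex function with minimizer $h^*$, and write $\Gamma=\Psi-\Psi(h^*)$. Let $P\succ0$ and $\tau\in(0,1/2]$. Let $\mathcal Z\subseteq[-\bar R,\bar R]^m$ be a closed convex set containing $h^*$, and let $\Pi$ be the projection onto $\mathcal Z$ in the norm $\|\cdot\|_P$. Put $\mathcal K=[-3\bar R,3\bar R]^m$.

> **Epoch** (from $h\in\mathcal K$). Set $z=\Pi(h)$ and repeat the following $\lceil4/\tau\rceil$ times.
>
> **Correction (optional):** Replace $h$ by a point of $\mathcal K$ at which $\Psi$ is no larger.
>
> **Step:** Compute $y=(1-\tau)h+\tau z$, $\ z^+=\Pi\big(z-\tau^{-1}P^{-1}\nabla\Psi(y)\big)$, $\ s=\tau(z^+-z)$, and $h^+=y+2s$. Replace $(h,z)$ by $(h^+,z^+)$.
>
> **Output:** The average of the points $h^+$.

Since $h^+=(1-\tau)h+\tau(2z^+-z)$, all these points stay in $\mathcal K$. Moreover, $\|s\|_\infty\le2\tau\bar R$, and both $y$ and $h^+$ lie within $\ell_\infty$-distance $6\tau\bar R$ of $h$.

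**Lemma 4.1.** Suppose that $\Gamma(h)\ge\frac{\tau^2}2\|h-h^*\|_P^2$ on $\mathcal K$, and that every step satisfies

$$\Psi(y+2s)\le\Psi(y)+\langle\nabla\Psi(y),s\rangle+\tfrac12\|s\|_P^2.\tag{4.2}$$

Then an epoch started at $h$ outputs a point with gap at most $\Gamma(h)/2$. Its corrections decrease $\Psi$ by at most $4\Gamma(h)$ in total.

### 4.2 Diagonal Phase

A diagonal phase runs $O(\Lambda)$ epochs from $h=0$, without corrections, using

$$\Psi=\Phi,\qquad P=40\operatorname{diag}(\bar p),\qquad\mathcal Z=[-R,R]^m,\qquad\tau=1/(32R).$$

Each price is updated from the demand history of its own good only.

**Proposition 4.1.** A diagonal phase finds $x$ with $\|x-x^*\|_\infty\le1$ in $O(\Lambda^2/\sqrt\delta)$ iterations.

### 4.3 Tree Phase

To keep the prices in a bounded region, we add soft walls:

$$G(x)=\Phi(x)+\sum_j\omega(x_j),\qquad\omega(w)=30\log(1+e^{w-2R})+30\log(1+e^{-w-2R}).$$

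The function $G$ is of logit type, and $\|\nabla G(0)\|_1\le5$. The phase starts from $x=0$ and $\theta=5$, and runs *stages* until $\theta<\eta^3$. A stage receives $x$ with $\|\nabla G(x)\|_1\le\theta$ and returns a point that satisfies this bound with $\theta/2$ in place of $\theta$. It has four steps.

**(S1) Order the goods.** To *probe* a good $u$, let $x'=x+\frac14\mathbf 1_{\{u\}}$. To probe node $0$, let $x'=x-\frac14\mathbf 1$. One iteration gives

$$\tilde W_{uv}=4\big(\nabla_vG(x)-\nabla_vG(x')\big)\qquad\text{for all goods }v\ne u.$$

Probe node $0$ first. Then repeatedly probe the unprobed good $v$ for which the sum of $\tilde W_{uv}$ over all probed $u$ is largest. Only these running sums are stored. Relabel the goods $1,\dots,m$ in the order of probing, and put $r_a=\sum_{b<a}\tilde W_{ba}$.

**(S2) Build a tree.** Define levels by $\ell(0)=-1$ and $\ell(a)=\max\{0,\lfloor\log_2(r_a/(2\theta))\rfloor\}$. The parent $\operatorname{pa}(a)$ is the largest $b<a$ with $\ell(b)<\ell(a)$. Let $T_a$ be the subtree rooted at $a$. With one iteration per good, measure

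$$d_a=4\big\langle\nabla G(x+\tfrac14\mathbf 1_{T_a})-\nabla G(x),\ \mathbf 1_{T_a}\big\rangle.$$

**(S3) Choose the geometry.** Use the coordinates $\xi_a=h_a-h_{\operatorname{pa}(a)}$. With $H=6\Lambda$, put

$$\|h\|_P^2=\sum_aP_a\xi_a^2,\qquad P_a=1000H(4d_a+\theta|T_a|),\qquad\mathcal Z=\{h:|\xi_a|\le R_a\text{ for all }a\}.$$

Here $R_a=4R$ if $\ell(a)=0$, and $R_a=2m\,2^{-\ell(a)}$ otherwise. Levels increase strictly along each path from the root. Hence $\|h\|_\infty\le4R+2m$ on $\mathcal Z$, and we may take $\bar R=5R$.

**(S4) Accelerate.** With $\tau=1/(2000R)$, run $O(\Lambda)$ epochs from $h=0$ on

$$\Psi(h)=G(x+h)+\tfrac{\tau^2}2\|h\|_P^2.$$

Before each step, apply the following correction: while some good $j$ has $J(h_j)>16\theta$, replace $h$ by $h-\frac1{16}\psi^{h_j}$. After the last epoch, return $x+h$.

**Proposition 4.2.** A tree phase finds $x$ with $\|x-x^*\|_\infty\le1$ in $O(m\Lambda^3)$ iterations.

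Economically, the probes discover groups of goods between which money moves easily, and the tree lets the prices of each group move together. A correction shrinks a price movement that has displaced too much money.

## 5 Recovery of Exact CE

The recovery oracle $\mathcal R$ of [6, Theorem 5.1] reads the market data and uses $O((m+n)^2)$ operations. It satisfies $\mathcal R(\mu,r)=\mu^*$ whenever $\|\mu-\mu^*\|_2\le r<\Delta^*/4$. Whether a candidate equals $\mu^*$ is a transportation feasibility problem [6, Appendix C]. Let $\underline p$ be the explicit lower bound on the CE prices from [6, Lemma 2.1].

**Corollary 5.1.** MAPM combined with $\mathcal R$ finds the exact CE prices in

$$O\Big(m\log^4\frac{2m}{\underline p\,\min\{\Delta^*,1\}}\Big)$$

iterations. For rational data, this is polynomial in the input size.

Since $\mathcal R$ already reads the data, it is natural to ask how quickly an exact CE can be obtained from the data directly.

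**Theorem 5.1.** Let $N=m+n+1$. An exact CE of a linear or quasi-linear Fisher market can be computed deterministically in $O(N^3\log N)$ arithmetic operations and comparisons. For rational data, all intermediate numbers have polynomial size.

### 5.1 Networks and Rounded Equilibria

Form a network whose nodes are the buyers, the goods, and a node $0$. For each $v_{ij}>0$, there is an arc $(i,j)$ with *gain* $\gamma_{ij}=v_{ij}$. In the quasi-linear case, there are also arcs $(i,0)$ with gain $1$. Each node $u\ne0$ carries a pair $(b_u,c_u)$, equal to $(B_i,0)$ for buyer $i$ and to $(0,1)$ for a good.

A vector of *potentials* $\pi>0$ is *feasible* if $\pi_w\ge\gamma_{uw}\pi_u$ on every arc $(u,w)$. An arc is *tight* if equality holds. A flow $f\ge0$ is *compatible* with $\pi$ if $\pi$ is feasible and $f$ uses only tight arcs. We write $y_u$ for the net inflow of $f$ at $u$.

Fix a CE. Let $f^*$ record its spending, including unspent money. Let $\pi^*$ be the price at each good, the reciprocal of the best bang-per-buck at each buyer, and $1$ at node $0$. Then $(f^*,\pi^*)$ is compatible, and

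$$\pi_0^*=1,\qquad y_u^*=c_u\pi_u^*-b_u\quad(u\ne0).\tag{5.1}$$

To *contract* an arc that is tight for $\pi^*$, merge its endpoints. Keep the potential of one endpoint, choosing node $0$ if it is involved, and express the other potential through the tightness equation. Rescale the affected gains and the coefficient $c$ accordingly, and add the two values of $b$ and the two values of $c$. Delete loops. Among parallel arcs, keep one of largest gain, which inherits their flow. After contraction, $(f^*,\pi^*)$ is still compatible and satisfies (5.1), and $y^*$ is additive under merging.

From $\underline p\le p_j^*\le1$, compute positive numbers $\underline\pi,\bar\pi$ with $\underline\pi<\pi_u^*<\bar\pi$ for all original nodes. Define nondecreasing functions $q_u$ as follows.

- $q_0\equiv1$.
- If $c_u>0$, then $q_u(y)$ is the projection of $(y+b_u)/c_u$ onto $[\underline\pi,\bar\pi]$.
- If $c_u=0$, then $q_u(y)=\underline\pi$ for $y\le-b_u$, and $q_u(y)=\bar\pi$ otherwise.

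For $u\ne0$, these definitions give

$$y<y_u^*\ \Rightarrow\ q_u(y)<\pi_u^*,\qquad y>y_u^*\ \Rightarrow\ q_u(y)>\pi_u^*.\tag{5.2}$$

**Definition 5.1.** For $\kappa>0$, a *$\kappa$-solution* is a compatible pair $(f,\pi)$ in which all flows are multiples of $\kappa$ and

$$q_u(y_u-\kappa/2)\le\pi_u\le q_u(y_u+\kappa/2)\qquad\text{for all }u.$$

Put $\mathcal E(\kappa)=\sum_{u\ne0}\min\{\kappa,|y_u^*|\}$. The key point is that a nearly balanced node contributes almost nothing to the rounding error.

**Lemma 5.1.** Every $\kappa$-solution satisfies $\|y-y^*\|_1\le3\mathcal E(\kappa)$. Each of its arcs with flow above $3N\kappa$ is tight for $\pi^*$.

**Lemma 5.2.** Let $(f,\pi)$ be compatible, with all flows multiples of $\kappa$. Then one can find a $\kappa$-solution $(f',\pi')$ with $O(1+\|y'-y\|_1/\kappa)$ runs of Dijkstra's algorithm.

### 5.2 The Scaling Algorithm

Let $g_{uw}$ be the largest product of gains along a directed path from $u$ to $w$. It is $1$ if $u=w$ and $0$ if there is no path. Define

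$$\kappa^\circ=\max_{u,w}\ \inf\{\kappa>0:\ g_{uw}\,q_u(-\kappa/2)\le q_w(\kappa/2)\}.$$

> **Scaling Recovery**
>
> **Initialization:** $f=0$, any feasible $\pi$, and $\kappa=2$.
>
> **Phase:** Apply Lemma 5.2 to obtain a $\kappa$-solution. Then take one of two actions, and repeat.
>
> - If $y\ne0$, contract all arcs with flow above $3N\kappa$, and halve $\kappa$.
> - If $y=0$, reset $f=0$ and compute $\kappa^\circ$. If $\kappa^\circ>0$, set $\kappa=\kappa^\circ/2$. If $\kappa^\circ=0$, stop and output $\pi_u=b_u/c_u$ for $u\ne0$, together with $\pi_0=1$.

Undoing the contractions gives the CE prices. Appendix C shows that all phases together use only $O(N\log N)$ shortest-path computations.

## 6 Conclusion and Future Directions

The iteration complexity of anonymous price adjustment in linear and quasi-linear Fisher markets is $\tilde\Theta(\min\{m,1/\sqrt\epsilon\})$, and linear memory suffices to attain it. An exact CE can be computed in a nearly cubic number of operations.

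We leave three problems open. The first is to reduce $m\log^4(m/\epsilon)$ to $m\log(m/\epsilon)$ while keeping linear memory. The second is to decide whether processes that are not anonymous can be polynomially faster. The third is to obtain comparable bounds from unsmoothed demand.

## A Missing Proofs of Sec. 3

### A.1 Proof of Lemma 3.1

**Part 1.** We have $\delta\,\partial D_j^\delta/\partial\mu_k=\sum_iB_i\lambda_{ij}(\lambda_{ik}-1_{j=k})$. The off-diagonal entries of this matrix are nonnegative, its $j$-th diagonal entry is at least $-D_j^\delta$, and its row sums are nonpositive. Hence the Jacobian of the map is nonnegative, with row sums at most $1/(1+\delta)$. The fixed-point equation is $\nabla\hat F_\delta=0$.

**Part 2.** Let $(\mu,\mu')$ be $(\mu^\delta,\mu^{2\delta})$ in either order. Let $\lambda,\lambda'$ be the corresponding shares and $p,p'$ the corresponding prices. Put $\rho=10\Lambda\delta$ and

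$$S_k=\{j\in[m]:\mu_j-\mu'_j>k\rho\},\qquad k\ge0.$$

We claim that for every buyer $i$ and every $k\ge1$,

$$\lambda_i(S_k)\le\lambda'_i(S_{k-1})+(m+1)e^{-\rho/(4\delta)}.\tag{A.1}$$

Let $A$ and $C$ be the maxima of $a_{ij}-\mu'_j$ over $S_k$ and over $V\setminus S_{k-1}$, respectively. If $A=-\infty$, the claim is trivial. Otherwise there are two cases.

- Suppose $A\le C+\rho/2$. At $\mu$, every good in $S_k$ has score at most $A-k\rho$, while some option has score at least $C-(k-1)\rho$. So $\lambda_i(S_k)\le me^{-\rho/(4\delta)}$.
- Suppose $A>C+\rho/2$. Then $\lambda'_i(V\setminus S_{k-1})\le(m+1)e^{-\rho/(4\delta)}$.

This proves (A.1). Its error term equals $(m+1)\eta^{5/2}\le\eta^2\le\eta\rho/2$. Multiplying by $B_i$, summing, and using market clearing gives

$$e^{k\rho}p'(S_k)\le p(S_k)\le p'(S_{k-1})+\eta\rho/2.$$

If $S_k\ne\emptyset$, then $p'(S_k)\ge\eta$, and so

$$p'(S_{k-1})\ge(e^{k\rho}-\rho/2)\,p'(S_k)\ge e^{k\rho/2}p'(S_k).$$

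If $S_0$ is empty, then $\mu\le\mu'$. Otherwise let $k$ be the largest index with $S_k\ne\emptyset$. The sets $S_0,\dots,S_k$ are strictly decreasing, so $k+1\le m$. Also $2\ge p'(S_0)\ge e^{\rho k^2/4}\eta$. Therefore

$$\max_j(\mu_j-\mu'_j)\le(k+1)\rho\le\min\Big\{m\rho,\ \rho+2\sqrt{\rho(\Lambda+\log2)}\Big\}.$$

The last entry is at most $8\Lambda\sqrt\delta$, because $\Lambda>19$ and $\delta\le1/100$. Taking both orders of $(\mu,\mu')$ proves the assertion.

**Part 3.** Let $\mu'_j=\max\{\mu_j^*,-\Lambda\}$. Then $F(\mu')\le F(\mu^*)+m\eta$. Using $\mu^\delta_j\le\log2$ and the minimality of $\mu^\delta$, we obtain

$$F(\mu^\delta)\le\hat F_\delta(\mu^\delta)+m\eta\le\hat F_\delta(\mu')+m\eta\le F(\mu^*)+\delta\log(m+1)+m\eta(\Lambda+2).$$

Here $m\eta(\Lambda+2)\le4m\sqrt\eta\le\epsilon/2$. By (3.1),

$$F(\mu)\le F(\mu^\delta)+2(e^\delta-1)+\delta\le F(\mu^\delta)+4\delta.$$

Finally, $\delta(4+\log(m+1))\le\epsilon/2$. ∎

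### A.2 Proof of Lemma 3.2

The upper bound in part 2 is immediate: $\varphi(t)$ is, up to sign, a sum of gradient differences over a subset of $[m]$. The second assertion of part 2 follows from nonnegativity. For $t$ strictly between $0$ and $h_j$, the summand $g$ contributes exactly $|g'(x_j+h_j)-g'(x_j)|$ to $\varphi(t)$, and $G_1$ contributes a nonnegative amount.

All remaining assertions are preserved by nonnegative combinations. So we may take $G(x)=\log\sum_{j\in V}e^{c_j-x_j}$. Let $\lambda$ and $\lambda'$ be the share vectors at $x$ and $x+h$. For some $\bar h\in[\min_Vh_j,\max_Vh_j]$, we have $\lambda'_j=\lambda_je^{\bar h-h_j}$. Moreover,

$$W_{jk}(x)=\lambda_j\lambda_k,\qquad u^\top\nabla^2G(x)u=\operatorname{Var}_\lambda(u),$$

$$\varphi(t)=\sum_{h_j>t}(\lambda_j-\lambda'_j)=\sum_{h_j\le t}(\lambda'_j-\lambda_j).\tag{A.2}$$

**Parts 1 and 2.** Each weight changes by a factor of at most $e^{2\operatorname{osc}(h)}$, and $e^{1/2}<2$. In (A.2), all terms of the first sum are nonnegative if $t\ge\bar h$. All terms of the second sum are nonnegative if $t\le\bar h$.

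**Part 3.** Let $S=\{j:h_j>t\}$ and $\sigma=\lambda(S)$. The odds of $S$ fall by a factor of at least $e^\gamma$, so

$$\varphi(t)\ge\sigma-\frac{\sigma e^{-\gamma}}{1-\sigma+\sigma e^{-\gamma}}\ge(1-e^{-\gamma})\sigma(1-\sigma).$$

Also $W(x;S)=\sigma(1-\sigma)$.

**Part 4.** Put $\beta=1-1/e$, $L=\{j:h_j\le\bar h-1\}$, and $X=\lambda'(L)$. By (A.2), we have three estimates.

- If $j\in L$, then $\varphi\ge\beta\lambda'_j$ on $(h_j,h_j+1)$. So $J(h_j)\ge\beta\lambda'_j\ge\beta\lambda_j$.
- If $h_j\ge\bar h+1$, then $\varphi\ge\beta\lambda_j$ on $(h_j-1,h_j)$. So $J(h_j)\ge\beta\lambda_j$.
- If $|h_j-\bar h|<1$, then $[h_j-2,h_j+2]$ contains $(\bar h-1,\bar h)$, on which $\varphi\ge\beta X$. So $J(h_j)\ge\beta X$.

Thus $X\lambda_j\le J(h_j)/\beta$ for every $j$. Let $\bar u=\sum_j\lambda_ju_j$. Outside $L$, we have $\lambda'_j\le e\lambda_j$. Hence

$$\begin{aligned}\operatorname{Var}_{\lambda'}(u)&\le\sum_j\lambda'_j(u_j-\bar u)^2\le e\operatorname{Var}_\lambda(u)+2\sum_{j\in L}\lambda'_ju_j^2+2X\sum_j\lambda_ju_j^2\\&\le e\operatorname{Var}_\lambda(u)+\frac4\beta\sum_jJ(h_j)u_j^2.\end{aligned}$$

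Finally, $4/\beta<7$ and $u_0=0$.

**Part 5.** Since $\sum_j(\lambda_j-\lambda'_j)=0$,

$$J(t)=\sum_j\lambda'_j\big(e^{h_j-\bar h}-1\big)\big(\chi_t(h_j)-\chi_t(\bar h)\big).$$

The two bracketed factors never have opposite signs. We also have $|e^w-1|\ge\frac15\min\{|w|,4\}$ and $|\chi_t(h_j)-\chi_t(\bar h)|\le\min\{|h_j-\bar h|,4\}$. Therefore

$$5J(t)\ge\sum_j\lambda'_j\big(\chi_t(h_j)-\chi_t(\bar h)\big)^2\ge\operatorname{Var}_{\lambda'}(\psi^t).\qquad∎$$

## B Missing Proofs of Sec. 4

### B.1 Proof of Lemma 4.1

Write $g=\nabla\Psi(y)$. The point $z^+$ minimizes $\langle g,\cdot\rangle+\frac\tau2\|\cdot-z\|_P^2$ over $\mathcal Z$. Comparing it with $z$ gives $\langle g,s\rangle\le0$. Comparing it with $h^*$, using strong convexity, gives

$$\langle g,s\rangle+\tfrac12\|s\|_P^2\le\tau\langle g,h^*-z\rangle+\tfrac{\tau^2}2\big(\|z-h^*\|_P^2-\|z^+-h^*\|_P^2\big).$$

Now $\tau(h^*-z)=(1-\tau)h+\tau h^*-y$. Convexity of $\Psi$ and (4.2) therefore imply

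$$\Gamma(h^+)\le(1-\tau)\Gamma(h)+\tfrac{\tau^2}2\big(\|z-h^*\|_P^2-\|z^+-h^*\|_P^2\big).$$

Let $h^0$ be the starting point, $h^t$ the result of step $t$, and $C$ the total decrease due to corrections. Summing over the steps gives

$$\tau\sum_{t\ge1}\Gamma(h^t)+(1-\tau)C\le\Gamma(h^0)+\tfrac{\tau^2}2\|\Pi(h^0)-h^*\|_P^2\le2\Gamma(h^0).$$

Both assertions follow, the first by convexity. ∎

### B.2 Proof of Proposition 4.1

Here $\bar R=R$. By (4.1), each price on $\mathcal K$ is within a factor $e^{3/4}<2.12$ of $\bar p_j$. Hence, on $\mathcal K$,

$$\nabla^2\Phi\succeq\delta\operatorname{diag}(p)\succeq\tfrac\delta{85}P\succeq\tau^2P.$$

This gives the growth hypothesis of Lemma 4.1.

We check (4.2). Let $p$ be the prices at $y$, and let $g=\nabla\Phi(y)$. Since $D_j^\delta\le p_j+|g_j|$,

$$\nabla^2\Phi(y)\preceq\operatorname{diag}(\delta p+D^\delta)\preceq\operatorname{diag}(2p+|g|).$$

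We have $\|s\|_\infty\le1/16$. By Lemma 3.2(1), the Hessian on the segment $[y,y+2s]$ is at most $2\nabla^2\Phi(y)$. Thus

$$\Phi(y+2s)\le\Phi(y)+2\langle g,s\rangle+8\sum_jp_js_j^2+4\sum_j|g_j|s_j^2.$$

The projection acts coordinatewise, so $g_js_j\le0$ for each $j$. Hence the last term is at most $-\langle g,s\rangle$. Also $8p_j\le20\bar p_j$, which proves (4.2).

The initial gap is at most $5R$. On $\mathcal K$, the gap is at least $\frac{\delta\eta}{10}\|x-x^*\|_\infty^2$. So $O(\Lambda)$ epochs suffice, and each takes $O(R)$ iterations. ∎

### B.3 Proof of Proposition 4.2

In a tree phase, $\delta R<11/(m\Lambda^3)<1/600$. We also have $0\le\omega''\le15$. Hence, at every point with $\ell_\infty$-norm at most $20R$, the weights of $G$ satisfy

$$\sum_{\{j,k\}}W_{jk}\le\tfrac12+\delta\|p\|_1+15m\le20m.\tag{B.1}$$

The function $\omega'$ is odd and increasing. It satisfies $\omega'(2R)>14$, and $|\omega'|\le30e^{-R}$ on $[-R,R]$. In particular,

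$$\|\nabla G(x^*)\|_1=\sum_j|\omega'(x_j^*)|\le\eta^3.$$

Consider a stage with base point $x$ and parameter $\theta\in[\eta^3,5]$. Apply Lemma 3.2(2) between $x^*$ and $x$, with $g=\omega$. This gives

$$|\omega'(x_j)|\le6,\qquad\text{and hence}\qquad\|x\|_\infty\le2R.\tag{B.2}$$

All points used in the stage therefore have norm at most $17R$, and (B.1) applies to them. Below, we abbreviate $W_{jk}=W_{jk}(x)$ and $W(S)=W(x;S)$.

**Lemma B.1.** The tree and the matrix $P$ have the following properties.

(a) If $\ell(a)\ge1$ and $S$ separates $a$ from $\operatorname{pa}(a)$, then $W(S)\ge2^{\ell(a)}\theta$.

(b) $P\succeq1000\,(\nabla^2G(x)+\theta I)$.

(c) $\sum_aP_aR_a\le4\cdot10^5R^2\theta$.

*Proof.* The numbers $\tilde W_{uv}$ and $d_a$ are averages of $W_{uv}(\cdot)$ and $W(\cdot\,;T_a)$ over segments of oscillation $1/4$. By Lemma 3.2(1), they are within a factor of $2$ of $W_{uv}$ and $W(T_a)$. By (B.1),

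$$\ell(a)\le\log_2(20m\eta^{-3})\le5.1\Lambda.$$

So there are at most $H$ nonnegative levels, and the tree has depth at most $H$.

(a) Fix $S$. Call $a$ a *switch* if $S$ separates $a-1$ from $a$. Let $C_a$ be the sum of $\tilde W_{bb'}$ over the separated pairs $b<b'\le a$. We claim that $r_a\le C_a$ at every switch.

At the first switch, equality holds. If $a'<a$ are consecutive switches, then $S$ separates $a$ from each of $a',\dots,a-1$. The greedy choice of $a'$ gives

$$r_a=\sum_{b<a'}\tilde W_{ba}+\sum_{a'\le b<a}\tilde W_{ba}\le r_{a'}+(C_a-C_{a'})\le C_a.$$

This proves the claim, so $W(S)\ge r_a/2$ at every switch.

If $S$ separates $a$ from $\operatorname{pa}(a)$, there is a switch $b$ with $\operatorname{pa}(a)<b\le a$. By the definition of the parent, $\ell(b)\ge\ell(a)\ge1$. Thus $r_b\ge2^{\ell(a)+1}\theta$.

(b) The difference $h_j-h_k$ is a signed sum of the at most $2H$ coordinates $\xi_a$ for which $T_a$ separates $j$ from $k$. The value $h_j$ is the sum of the at most $H$ coordinates $\xi_a$ with $j\in T_a$. By the Cauchy–Schwarz inequality,

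$$h^\top\nabla^2G(x)h+\theta\|h\|_2^2\le\sum_a\big(2H\,W(T_a)+H\theta|T_a|\big)\xi_a^2\le\|h\|_P^2/1000.$$

(c) First, $T_a$ is the interval $\{a,\dots,a'-1\}$, where $a'$ is the first index after $a$ with $\ell(a')\le\ell(a)$, or $m+1$ if there is none. Indeed, every $b$ with $a<b<a'$ has its parent in $[a,b)$. If $b\ge a'$ and $\operatorname{pa}(b)<a'$, then $\ell(\operatorname{pa}(b))<\ell(b)\le\ell(a')\le\ell(a)$, which forces $\operatorname{pa}(b)<a$.

Fix $\ell\ge0$. Split $0,1,\dots,m$ into intervals by cutting before each good of level at most $\ell$. The subtrees $T_a$ with $\ell(a)=\ell$ are distinct intervals of this partition. If $v$ lies in an interval that starts at $b\ge1$, the greedy choice of $b$ gives

$$\sum_{b'<b}\tilde W_{b'v}\le r_b<4\cdot2^\ell\theta.$$

So the pairs lying in different intervals have total $W$-weight at most $8m2^\ell\theta$. It follows that

$$\sum_{\ell(a)=\ell}d_a\le32m2^\ell\theta,\qquad\sum_{\ell(a)=\ell}P_a\le129000\,Hm2^\ell\theta.$$

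Since $Hm=6R/11$, summing over the levels gives

$$\sum_aP_aR_a\le129000\,\theta\,(4HmR+2H^2m^2)\le4\cdot10^5R^2\theta.\qquad∎$$

We now verify the hypotheses of Lemma 4.1 for step (S4). The growth hypothesis holds because of the quadratic term in $\Psi$.

**The minimizer lies in $\mathcal Z$.** The minimizer $h^*$ satisfies

$$\big(\nabla G(x+h^*)-\nabla G(x)\big)+\tau^2Ph^*=-\nabla G(x).$$

Sum this equation over $\{j\in V:h_j^*>t\}$, giving each vector the $0$-th coordinate that makes its total zero. The term $Ph^*$ contributes the sum of $P_a|\xi_a|$ over the tree edges that cross level $t$, which is nonnegative. Hence $\varphi(t)\le\theta$ for all $t$ when $h=h^*$.

By Lemma 3.2(2) and (B.2), we get $|\omega'(x_j+h_j^*)|\le11$. So $\|x+h^*\|_\infty\le2R$ and $\|h^*\|_\infty\le4R$. This gives $|\xi_a|\le R_a$ when $\ell(a)=0$, because then $\operatorname{pa}(a)=0$.

Now let $\ell(a)\ge1$. Consider a gap of length $\gamma$ between consecutive values of $h^*$, lying between $h_a^*$ and $h^*_{\operatorname{pa}(a)}$. Lemmas 3.2(3) and B.1(a) give $1-e^{-\gamma}\le2^{-\ell(a)}\le1/2$. Hence $\gamma\le2^{1-\ell(a)}$. There are at most $m$ gaps, so $|\xi_a|\le R_a$.

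Thus $h^*\in\mathcal Z$. We also obtain

$$\Gamma(0)\le4R\theta,\qquad\|\nabla G(x+h^*)\|_1=\tau^2\|Ph^*\|_1\le2\tau^2\sum_aP_aR_a\le\theta/5.\tag{B.3}$$

**Corrections.** Suppose $J=J(t)>16\theta$, and write $\psi=\psi^t$. A correction applies the map $w\mapsto w-(\chi_t(w)-\chi_t(0))/16$ to each coordinate of $h$. This map is $1$-Lipschitz and fixes $0$. It therefore increases neither $\|h\|_\infty$ nor $\|h\|_P$.

Since $\|\psi\|_\infty\le\operatorname{osc}(\psi)\le4$, we have $\langle\nabla G(x+h),\psi\rangle\ge J-4\theta$. By parts 1 and 5 of Lemma 3.2,

$$G(x+h)-G(x+h-\psi/16)\ge\frac{J-4\theta}{16}-\frac{5J}{256}\ge\frac{7\theta}{16}.$$

So each correction decreases $\Psi$ by at least $7\theta/16$. In particular, each correction loop terminates.

**Steps.** When a step is taken, $J(h_j)\le16\theta$ for all goods $j$. Lemmas 3.2(4) and B.1(b) give

$$\nabla^2G(x+h)\preceq e\nabla^2G(x)+112\,\theta I\preceq0.112\,P.$$

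The segment $[y,y+2s]$ lies within distance $6\tau\bar R<1/8$ of $h$. By Lemma 3.2(1), on this segment

$$\nabla^2\Psi\preceq(0.224+\tau^2)P\preceq P/4.$$

Together with $\langle\nabla\Psi(y),s\rangle\le0$, this proves (4.2).

**Cost of a stage.** By Lemma 4.1, each epoch halves $\Gamma$. The corrections in all epochs together decrease $\Psi$ by at most $8\Gamma(0)\le32R\theta$, so there are $O(R)$ of them.

By Lemma B.1(b) and (B.1), on $\mathcal K$ we have

$$\Gamma(h)\ge\tfrac12\tau^2\theta\|h-h^*\|_\infty^2,\qquad\|\nabla G(x+h)-\nabla G(x+h^*)\|_1\le80m\|h-h^*\|_\infty.$$

After $O(\log(mR/\theta))=O(\Lambda)$ epochs, the last quantity is at most $\theta/4$. By (B.3), $\|\nabla G(x+h)\|_1\le\theta/2$, as required. The stage uses $O(m+R\Lambda)=O(m\Lambda^2)$ iterations.

**End of the phase.** After $O(\Lambda)$ stages, $\|\nabla G(x)-\nabla G(x^*)\|_1\le2\eta^3$. Apply Lemma 3.2(2) to the summand $\bar p_je^{\delta x_j}/\delta$. It shows that the prices of good $j$ at $x$ and $x^*$ differ by at most $2\eta^3$. By (3.1),

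$$|e^{\delta(x_j-x_j^*)}-1|\le2\eta^2\le\delta/2.$$

Hence $|x_j-x_j^*|\le1$. ∎

### B.4 Proof of Theorem 4.1

By (3.1), $\|\mu^{\delta_0}\|_\infty\le\Lambda$. Lemma 3.1(1) shows that the warm start reaches distance $\delta_0$ from $\mu^{\delta_0}$ in $O(\Lambda^2\log\Lambda)$ iterations. Propositions 4.1 and 4.2 maintain $\|\mu-\mu^\delta\|_\infty\le\delta$. Lemma 3.1(3) then proves correctness.

The costs of the diagonal phases form a geometric series with sum

$$O\big(\Lambda^2\min\{\delta_\epsilon^{-1/2},\ m\Lambda^2\}\big).$$

There are $O(\Lambda)$ tree phases, with total cost $O(m\Lambda^4)$. They occur only if $m\Lambda^2=O(\delta_\epsilon^{-1/2})$. Since $\delta_\epsilon^{-1}=O(\Lambda/\epsilon)$ and $\Lambda=O(\log(m/\epsilon))$, the iteration bound follows.

MAPM stores a constant number of vectors and one tree. In the coordinates $\xi$, the matrix $P$ is diagonal and $\mathcal Z$ is a box. Changing coordinates for a point or a gradient takes $O(m)$ operations. All values $J(h_j)$ are obtained by sorting $h$ and taking prefix sums.

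Finally, until the first tree phase, each price is the same function of the demand history of its good. The first execution of (S1) names one good per iteration. After that, every good has been named. So MAPM is anonymous. ∎

### B.5 Proof of Theorem 4.2

We use unnormalized budgets and divide by $\|B\|_1$ at the end.

**The two markets.** In market I, the goods $1,\dots,2k$ form one cycle. In market II, they form two cycles of length $k$. Each edge is a buyer with budget $1$ who values its two endpoints at $3$ and all other goods at $0$. One more buyer has budget $1$ and wants only good $1$. Each of the other $m-2k$ goods is wanted by its own buyer, who has budget $1/m$ and wants nothing else. These single-good buyers also have value $3$. Both markets have the same total budget, which is at most $2k+2\le3k$.

On a cycle of length $r$ that contains good $1$, every CE price equals $1+1/r$. To see this, number the cycle $1,\dots,r$. Let the buyer on the edge from $j$ to its successor spend $j/r$ on good $j$ and the rest on the successor. On a cycle without good $1$, every price is $1$. All prices are below $3$, so these are the equilibria for both kinds of utility.

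For each of the $2k$ cycle goods, the log-prices in the two markets differ by at least $1/(3k)$. Any output therefore errs by at least $1/(6k)$ on that good in one of the markets. By (2.1), its gaps in the two markets sum to at least $2k/(108k^2)$. After normalization, one of them is at least $1/(324k^2)>\epsilon$. So no output is correct for both markets, however the goods are arranged on the cycles.

**The adversary.** We maintain a path $A$ of cycle goods, starting with good $1$ alone. The cycle goods outside $A$ will be unnamed and will have identical demand histories.

In an iteration, if the process names a cycle good outside $A$, append it to one end of $A$. By anonymity, all cycle goods still outside $A$ receive a common price. Append one of them to each end of $A$.

Now consider any completion of $A$ to market I or market II. Every edge outside $A$ joins two goods with the common price. So the demand vector is the same in all completions, and all cycle goods outside $A$ have equal demand. Answer with this vector. A completion of a later path also completes all earlier paths, so the answers remain consistent.

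After $T$ iterations, $|A|\le3T+1$. If $T\le(k-1)/3$, then $A$ can be completed to either market, and the output fails in one of them. ∎

## C Missing Proofs of Sec. 5

### C.1 Proof of Lemma 5.1

Put $r_u=\pi_u/\pi_u^*$, so that $r_0=1$. An arc $(u,w)$ that is tight for $\pi$ has $r_w\le r_u$. An arc that is tight for $\pi^*$ has $r_w\ge r_u$. Hence, if $S$ is an upper level set of $r$, no flow of $f$ enters $S$ and no flow of $f^*$ leaves it. In particular,

$$y(S)\le0\le y^*(S).\tag{C.1}$$

Take $S=\{u:r_u>1\}$, and put $e_u=\min\{\kappa,|y_u^*|\}$. A multiple of $\kappa$ within $\kappa/2$ of $y_u^*$ is a nearest multiple, so it lies within $e_u$ of $y_u^*$.

- For $u\in S$, we have $q_u(y_u+\kappa/2)>\pi_u^*$. By (5.2), $y_u+\kappa/2\ge y_u^*$. Hence $(y_u^*-y_u)_+\le e_u$.
- For $u\notin S\cup\{0\}$, we have $q_u(y_u-\kappa/2)\le\pi_u^*$. In the same way, $(y_u-y_u^*)_+\le e_u$.

By (C.1) and the first estimate,

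$$\sum_{u\in S}(y_u-y_u^*)_+\le\sum_{u\in S}(y_u^*-y_u)_+\le\sum_{u\in S}e_u.$$

Together with the second estimate, this gives $\sum_{u\ne0}(y_u-y_u^*)_+\le\mathcal E(\kappa)$. The symmetric argument with $\{u:r_u<1\}$ bounds the negative parts by $\mathcal E(\kappa)$. Net inflows sum to zero, so $|y_0-y_0^*|\le\mathcal E(\kappa)$. This proves the first assertion.

Suppose that an arc $(u,w)$ carries flow and is not tight for $\pi^*$. Then $r_w<r_u$, so the arc leaves $S=\{a:r_a\ge r_u\}$. No flow enters this set. Therefore

$$f_{uw}\le-y(S)\le y^*(S)-y(S)\le3\mathcal E(\kappa)\le3N\kappa.\qquad∎$$

### C.2 Proof of Lemma 5.2

Consider the problem of minimizing

$$\sum_{(u,w)}(-\log\gamma_{uw})f_{uw}+\sum_uQ_u(y_u)\qquad\text{over }f\ge0.\tag{C.2}$$

Here $Q_u$ is convex and piecewise linear, with slope $\log q_u(k\kappa+\kappa/2)$ on $[k\kappa,(k+1)\kappa]$ for each integer $k$. Logarithms serve only the exposition; the algorithm multiplies and compares gains.

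Since $\pi^*$ is feasible, the objective is at least $\sum_u(Q_u(y_u)-y_u\log\pi_u^*)$. By (5.2) and $q_0\equiv1$, it is bounded below.

Add a source and a sink. Join the source to each node $u$ by arcs of capacity $\kappa$ with the successive marginal costs of lowering $y_u$ from its initial value. Join $u$ to the sink by arcs of capacity $\kappa$ with the successive marginal costs of raising it. Compatibility of $(f,\pi)$ shows that the initial residual network has no negative cycle.

Run the successive shortest path algorithm [1, Sec. 9.7]. It sends $\kappa$ units along a cheapest source–sink path as long as that path has negative cost. Each path is found by one run of Dijkstra's algorithm on reduced costs, since only the cheapest unused source and sink arc at each node matters. The algorithm maintains a minimum-cost flow for the current flow value. Path costs take finitely many values and the objective is bounded below, so the algorithm terminates. Its final flow is optimal over all flow values, and hence gives a minimizer $f'$ of (C.2).

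No node both receives flow from the source and sends flow to the sink. Otherwise, cancelling $\kappa$ units of each would lower the flow value without raising the cost, by convexity of $Q_u$. This is impossible, because each augmentation strictly decreased the minimum cost. Hence the number of augmentations is exactly $\|y'-y\|_1/(2\kappa)$.

Let $g'_{uw}$ be the largest gain of a path from $u$ to $w$ in the residual network of $f'$, where reverse arcs have reciprocal gains. Optimality of $f'$ gives

$$g'_{uw}\,q_u(y'_u-\kappa/2)\le q_w(y'_w+\kappa/2).$$

One more run of Dijkstra's algorithm computes $\pi'_w=\max_ug'_{uw}\,q_u(y'_u-\kappa/2)$. Then $(f',\pi')$ is a $\kappa$-solution. ∎

### C.3 Proof of Theorem 5.1

**Correctness.** By Lemma 5.1, each contracted arc is tight for $\pi^*$. It is also tight for the current $\pi$, so the current pair remains compatible.

A $\kappa$-solution with $y=0$ exists if and only if

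$$g_{uw}\,q_u(-\kappa/2)\le q_w(\kappa/2)\qquad\text{for all }u,w.$$

Necessity follows from feasibility of the potentials. For sufficiency, take $f=0$ and $\pi_w=\max_ug_{uw}q_u(-\kappa/2)$. The condition is monotone in $\kappa$. So such a solution exists for every $\kappa>\kappa^\circ$, and for no $\kappa<\kappa^\circ$.

It follows that $\kappa$ at least halves between phases. It also follows that a phase ending with $y=0$ is either the last phase or is followed by a phase ending with $y\ne0$.

If $\kappa^\circ=0$, Lemma 5.1 with $\kappa\to0$ gives $y^*=0$. A node $u\ne0$ with $c_u=0$ is a single buyer and has $y_u^*=-B_u\ne0$, so no such node remains. By (5.1), the output is $\pi^*$. One maximum flow computation on the tight arcs then gives a CE allocation.

**Cost of a phase.** Give a phase the weight

$$w=\frac{\mathcal E(\kappa)}\kappa=\sum_{u\ne0}\min\Big\{1,\frac{|y_u^*|}\kappa\Big\},$$

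where the sum runs over the nodes present in that phase. Let $y^{\rm in}$ be the net inflow at the start of the phase. There are three cases.

- In the first phase, $\|y^{\rm in}-y^*\|_1\le2=\kappa$.
- After a halving, $\|y^{\rm in}-y^*\|_1\le6\kappa w_{\rm prev}$, where $w_{\rm prev}$ is the previous weight. This follows from Lemma 5.1, because contraction does not increase this norm.
- After setting $\kappa=\kappa^\circ/2$, the zero flow belongs to a $4\kappa$-solution. So $\|y^{\rm in}-y^*\|_1\le3\mathcal E(4\kappa)\le12\kappa w$.

By Lemmas 5.1 and 5.2, the phase uses $O(1+w+w_{\rm prev})$ runs of Dijkstra's algorithm.

If the phase ends with $y\ne0$, then some $u\ne0$ has $|y_u|\ge\kappa$. Hence $\kappa\le\min\{\kappa,|y_u^*|\}+3\mathcal E(\kappa)\le4\kappa w$, so $w\ge1/4$. Consequently, both the number of phases and the number of Dijkstra runs are $O(1+\sum w)$, where the sum is over all phases.

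**Total weight.** At most $2N$ nodes ever exist, counting merged nodes as new. Fix one of them, $u\ne0$. The value $y_u^*$ is constant during its lifetime.

Suppose that $|y_u^*|>9N^2\kappa$ in some phase. By Lemma 5.1, $|y_u|>6N^2\kappa$ at the end of that phase. Node $u$ has at most $2N$ incident arcs, so one of them carries more than $3N\kappa$. Hence $u$ is merged at once.

Since $\kappa$ at least halves between phases, $u$ is present in only $O(\log N)$ phases with $\kappa\le|y_u^*|$. Its contributions to the weights of all earlier phases form a geometric series with sum at most $2$. Therefore $\sum w=O(N\log N)$.

**Operations and sizes.** A run of Dijkstra's algorithm takes $O(N^2)$ operations. We maintain the table $g$ explicitly. Contracting $(u,w)$ amounts to adding a reverse arc, so the table is updated by

$$g_{ab}\leftarrow\max\{g_{ab},\ g_{aw}\,g_{ub}/\gamma_{uw}\}$$

in $O(N^2)$ operations. There are fewer than $N$ contractions. Each infimum in the definition of $\kappa^\circ$ involves piecewise linear functions with $O(1)$ pieces, so $\kappa^\circ$ also costs $O(N^2)$ operations. The total is $O(N^3\log N)$.

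Gains are products of polynomially many input numbers and their reciprocals. Each $c_u$ is a sum of at most $N$ such products. Each $\kappa$ is either $2$ or a value of $\kappa^\circ$, divided by $2^k$ with $k=O(N\log N)$. Flows are signed sums of the augmentations made since the last reset. Each potential is a path gain times a value of some $q_u$. Hence all numbers have polynomial size. ∎

### C.4 Proof of Corollary 5.1

For $k=0,1,\dots$, put $r_k=2^{-2^k}$ and run MAPM with $\epsilon=\underline p\,r_k^2/3$. By (2.1), its output satisfies $\|\mu-\mu^*\|_2\le r_k$. Compute $\mathcal R(\mu,r_k)$, and stop if the result is optimal.

This happens no later than the first $k$ with $r_k<\Delta^*/4$. For that $k$, we have $r_k\ge\min\{\Delta^*/4,1/2\}^2$. Summing the bound of Theorem 4.1 over the runs gives the stated number of iterations.

For rational data, Theorem 5.1 shows that $p^*$ has polynomial size. If $\Delta^*$ is finite, then $e^{\Delta^*}$ is a rational number greater than $1$ of polynomial size. Hence $\log(1/\min\{\Delta^*,1\})$ is polynomially bounded, and so is $\log(1/\underline p)$. ∎
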